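\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmunnumbered}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\lc}{\lesssim}
\newcommand{\inn}[2]{\langle #1,#2\rangle}

\begin{document}

\title[An endpoint Sobolev estimate for generalized Radon transforms]
{The endpoint $L^4$-Sobolev estimate for a class of integral operators with one-sided fold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

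\begin{abstract}
We show that generalized Radon transforms along curves in a three-dimensional manifold, with folding canonical relations, map $L^p$ to $L^p_{1/p}$ precisely when $p\ge 4$, the critical exponent included. Only the left projection has to be a fold. The right projection may be of any finite type or a blowdown, and it is unrestricted if the family of curves is real analytic.
\end{abstract}

\maketitle

\section{Introduction}

Consider convolution with a smooth compactly supported density on a curve in $\R^3$ whose curvature and torsion do not vanish. Pramanik and Seeger \cite{PS07} used an inequality of Wolff \cite{W} to show that this operator gains $1/p$ derivatives on $L^p$ for large $p$. With the decoupling theorem of Bourgain and Demeter \cite{BD} their range becomes $p>4$. Oberlin and Smith \cite{OS} had shown that such a gain is impossible for $p<4$. This paper is about the remaining exponent $p=4$, for variable families of curves.

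Let $\Omega_L,\Omega_R$ be three-dimensional manifolds, and let $\cM\subset\Omega_L\times\Omega_R$ be a four-dimensional submanifold whose projections to both factors are submersions. The sections $\cM_x\subset\Omega_R$ and $\cM^y\subset\Omega_L$ are then curves. With $\chi_\circ\in C^\infty_c$ and arclength measure $d\sigma_x$ put
\[
\cR f(x)=\int_{\cM_x}f(y)\chi_\circ(x,y)\,d\sigma_x(y).
\]
This is a Fourier integral operator with canonical relation $\mathcal C=(N^*\cM)'$. We denote the projections of $\mathcal C$ to $T^*\Omega_L$ and $T^*\Omega_R$ by $\pi_L$ and $\pi_R$, and ask when
\begin{equation}\label{main}
\cR:L^p_{\mathrm{comp}}(\Omega_R)\to L^p_{1/p,\mathrm{loc}}(\Omega_L)
\end{equation}
is continuous.

Pramanik and Seeger \cite{PS} proved \eqref{main} for $4<p<\infty$ when all singularities of both projections are Whitney folds. They conjectured that the assumption on $\pi_R$ is unnecessary, and reached the range $p>\frac{10\mathfrak t+2}{2\mathfrak t+1}$ for $\pi_R$ of finite type $\mathfrak t$. Bentsen \cite{Be} obtained $p>4$ when $\pi_R$ is a blowdown. For convolution operators in higher dimensions see \cite{BGHS}, \cite{KLO}. These papers all leave the critical exponent open. They split the operator according to the distance to the singular set and sum a geometric series. At the critical exponent that series has no decay, and decoupling adds an $\eps$-loss to each term.

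\subsection*{Statement of the main result}
Suppose that the only singularities of $\pi_L$ are Whitney folds. Then $\Theta=\det D\pi_R$ vanishes simply on a hypersurface $\cL\subset\mathcal C$, along which $\ker D\pi_R$ is one-dimensional. Let $V_R$ be a kernel field, that is, a nonvanishing vector field spanning this kernel on $\cL$. We call $\pi_R$ \emph{tame} if near each point of $\cL$ there are $N$ and $C$ with
\begin{equation}\label{tame}
|V_R^{N+1}\Theta|\le C\sum_{i=0}^N|V_R^i\Theta|.
\end{equation}
The ideals $(\Theta,V_R\Theta,\dots,V_R^i\Theta)$ do not depend on the coordinates or on $V_R$, and hence neither does this property. It holds in each of the following cases.
\begin{itemize}
\item $\pi_R$ is a fold or has finite type. The right side is then bounded below.
\item $\pi_R$ is a blowdown. Then $V_R\Theta$ is a smooth multiple of $\Theta$.
\item $\cM$ is real analytic. The ideals above then stabilize, because the ring of analytic germs is Noetherian.
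\end{itemize}

\begin{thm}\label{mainthm}
Assume that the only singularities of $\pi_L$ are Whitney folds and that $\pi_R$ is tame. Then \eqref{main} holds for
\[
4\le p<\infty .
\]
Unless $\chi_\circ$ vanishes identically on $\cM$, it fails for every $1<p<4$.
\end{thm}

Thus the main theorem of \cite{PS} holds at the endpoint. The conjecture made there holds, also at the endpoint, for all finite type and all real analytic families. The further hypothesis in \cite{PS} and \cite{Be} that $\cL\to\cM$ be a submersion turns out to be automatic (\S\ref{coord}). We do not know whether the $L^4$ estimate holds for smooth families that are not tame; see \S\ref{last}.

The proof modifies the scheme of \cite{PS} in three ways. First, the decomposition of Phong and Stein \cite{PhS} is replaced by one that also measures the derivatives $V_R^i\Theta$. The pieces satisfy a Bessel inequality, and each has a characteristic length $r$ along the curves $\cM^y$. This builds on the $L^2$ methods of Cuccagna \cite{Cu} and Comech \cite{Co}; sorting by the signs of the $V_R^i\Theta$ is a device from \cite{Co}. Second, we decouple in $L^4$ without loss. Third, we group the pieces by $r$ instead of by frequency, and show that different groups live on essentially disjoint sets.

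The second step combines the high-low method of \cite{GMW}, \cite{GWZ} with a weighted variant of the refined decoupling of \cite{GIOW}; see \cite{CLPY} for another weighted formulation. Coefficients are frozen as in \cite{PS} and \cite{BHS}. Weights and a high-low splitting are also used in the recent preprint \cite{Lossless} on lossless decoupling for positively curved hypersurfaces. The only decoupling result that we quote is the theorem of \cite{BD}.

\medskip
\noindent\emph{Notation.}
The spectrum of a function is the support of its Fourier transform. We fix an even $\eta\in C_c^\infty(-2,2)$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. For $\mu\in2^{\Z}$ the operator $P_\mu$ has multiplier $\eta(|\xi|/\mu)-\eta(2|\xi|/\mu)$. We fix $w\approx(1+|x|)^{-10}$ on $\R^3$ with spectrum in $\{|\xi|\le1/2\}$ and set $w_R=R^{-3}w(\cdot/R)$, so that $w_R*w_{R'}\approx w_{\max(R,R')}$. The letter $c$ stands for small positive constants.

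\section{Generalized Radon transforms in local coordinates}\label{coord}

By a partition of unity we may work near one point of $\cM$. Write $x=(x',x_3)$ and $y=(y',t)$, and denote $t$-derivatives by dots. In suitable coordinates $\cM=\{y'=S(x,t)\}$ with $S_{x'}$ invertible, and
\[
\cR f(x)=\int f(S(x,t),t)\,\chi(x,t)\,dt .
\]
Put $U=-S_{x'}^{-1}S_{x_3}$ and
\[
X_t=\partial_{x_3}+\inn{U(x,t)}{\nabla_{x'}},\qquad Y_t=\inn{\dot U(x,t)}{\nabla_{x'}}.
\]
Then $X_tS(\cdot,t)=0$, and differentiation in $t$ gives $X_t\dot S=-Y_tS$.

In the coordinates $(x,\xi',t)$ on $\mathcal C$ the map $\pi_L$ is $(x,\xi',-\inn{\xi'}{U})$. It is singular where $\inn{\xi'}{\dot U}=0$, and it is a fold there exactly if $\inn{\xi'}{\ddot U}\ne0$. So the fold hypothesis says that \emph{$\dot U$ and $\ddot U$ are linearly independent}. In particular $\dot U\neq0$, and $\cL=\{\xi'\perp\dot U\}$ projects submersively to $\cM$.

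After a linear change of $y'$ we have $S_{x'}\dot U=e_1$ and $S_{x'}\ddot U=e_2$ at the base point. Nearby define $m$, $\phi$ and $\Delta_i$ by
\[
Y_tS=m(x,t)\,(1,-\phi(x,t)),\qquad
\Delta=\frac{\tau_1-\phi\tau_2}{|\tau|},\qquad \Delta_i=X_t^i\Delta .
\]
In the coordinates $(x,t,\tau)$, where $\xi'=S_{x'}^\intercal\tau$, the map $\pi_R$ is $(S,t,\tau,-\inn\tau{\dot S})$. Hence $X_t$ is a kernel field and $\Theta$ is a nonvanishing multiple of $\Delta$. By homogeneity, \eqref{tame} gives
\begin{equation}\label{H}
|\Delta_{N+1}|\lc\sum_{i=0}^N|\Delta_i|
\end{equation}
for $(x,t)$ near the base point and all $\tau\ne0$.

Let $\eps_0>0$ be small. After translations, and with $S(x,0)$ as the new variable $x'$, we may assume that $S(x,0)=x'$ and that $\chi$ is supported in $\{|x|<\eps_0,\ 0<t<\eps_0\}$. For $|x|\le10\eps_0$ and $0\le t\le\eps_0$ we then have \eqref{H} and
\begin{equation}\label{normal}
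\dot U=e_1+O(\eps_0),\quad \ddot U=e_2+O(\eps_0),\quad m=1+O(\eps_0),\quad \phi=O(\eps_0).
\end{equation}
The constants here and the bounds for derivatives of $S$ do not depend on $\eps_0$. Once $\eps_0$ is fixed, other constants may depend on it. By cutting off $S(x,t)-x'$ and $\phi$ outside a fixed ball, we arrange that $x\mapsto(S(x,t),x_3)$ is a diffeomorphism of $\R^3$, uniformly in $0\le t\le\eps_0$, and that $\phi$ is globally Lipschitz.

For $0<r\le1$ let
\[
B_r(x,t,\tau)=\max_{0\le i\le N}r^i|\Delta_i(x,t,\tau)| .
\]
By \eqref{H} we also have $r^{N+1}|\Delta_{N+1}|\lc B_r$.

\begin{lemma}\label{fiber}
Fix $t$ and $\tau$. Let $|x|\le\eps_0$, $|h|\le2\eps_0$ and $x^*=\exp(hX_t)x$.

(i) If $|h|\le r$, then $B_r(x^*)\lc B_r(x)$.

(ii) There is $c_N>0$ with the following property. Let $|h|\ge r$, and suppose that for some signs $\varsigma_0,\dots,\varsigma_N$ the inequalities $\varsigma_i\Delta_i\ge-c_NB_r(x^*)$ hold at both $x$ and $x^*$. Then
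\[
|\inn\tau{\dot S(x^*,t)-\dot S(x,t)}|\gtrsim|\tau|\,|h|\,B_r(x^*).
\]
\end{lemma}

\begin{proof}
Along the flow, the derivative of the vector $(r^i\Delta_i)_{i\le N}$ is $O(1/r)$ times its length. Gronwall's inequality gives (i).

For (ii) we first show that the following holds for small $c_N$. If $\|p\|_{C^N[0,1]}=1$, $\|p^{(N+1)}\|_\infty\le c_N$, and $\varsigma_ip^{(i)}\ge-c_N$ at $0$ and $1$ for all $i\le N$, then $|\int_0^1p|\ge c_N$. Otherwise compactness yields a nonzero polynomial $p$ of degree at most $N$ with $\int_0^1p=0$ and $\varsigma_ip^{(i)}\ge0$ at $0$ and $1$. By downward induction on $i$, as in Thom's lemma, each $p^{(i)}$ is monotone on $[0,1]$ and $\varsigma_ip^{(i)}\ge0$ there. For $i=0$ this is a contradiction.

Now let $p(b)=\Delta(\exp(bhX_t)x)$, so that $p^{(i)}=h^i\Delta_i$. Then $\|p\|_{C^N}\ge B_r(x^*)$, and $\|p^{(N+1)}\|_\infty\lc\eps_0\|p\|_{C^N}$ by \eqref{H}. Using the signs $\varsigma_i(\operatorname{sgn}h)^i$ we get $|\int_0^1p|\ge c_N\|p\|_{C^N}$. The quantity to be estimated equals $|\tau||h||\int_0^1mp|$, and $m=1+O(\eps_0)$.
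\end{proof}

We record two elementary facts. Let $v$ be a $C^3$ curve in $\R^3$, defined on a bounded interval, with $|\det(v,v',v'')|\gtrsim1$. For $\xi\ne0$,
\begin{equation}\label{count}
\#\{b\in s\Z:\ |\inn\xi{v(b)}|\le\epsilon|\xi|\}\lc1+\epsilon^{1/2}/s.
\end{equation}
Indeed, on each of $O(1)$ subintervals some derivative of $\inn\xi v$ of order at most two has size $|\xi|$. Next, let the functions $g_T$ be supported in boundedly overlapping cubes $T$ of side $R$. Truncating the kernel of $P_\mu$ to $|x|\le R$ shows that
\begin{equation}\label{cubes}
\Big\|P_\mu\sum_Tg_T\Big\|_2^2\lc\sum_T\|P_\mu g_T\|_2^2+(\mu R)^{-2}\sum_T\|g_T\|_2^2 .
\end{equation}

\section{Some model operators}\label{examples}

The two-sided fold condition is stable under perturbation. So Theorem \ref{mainthm} covers every small smooth perturbation of the translates of a compact curve with nonvanishing curvature and torsion. It also covers the restricted X-ray transforms and Heisenberg convolutions of \cite[\S4]{PS}, or their adjoints, including the exceptional parameters discussed there.

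More degenerate examples are given near the origin by
\begin{equation}\label{model}
S(x,t)=\big(x_1-x_3t,\ x_2-\tfrac12x_3t^2-\Phi(x_3,t)\big).
\end{equation}
Here $U=(t,\frac12t^2+\Phi_{x_3})$, so $\pi_L$ is a fold if $\ddot\Phi_{x_3}\ne-1$. Moreover $X_t^i\phi=-\partial_{x_3}^{i+1}\dot\Phi$ for $i\ge1$. If $\Phi=x_3^{\mathfrak t+1}t$, then $\pi_R$ has type $\mathfrak t$. If $\Phi=x_3^2t^2$, then $\pi_R$ is neither of finite type nor a blowdown, so the theorems of \cite{PS} and \cite{Be} do not apply. In both cases \eqref{main} holds for $4\le p<\infty$.

\section{Basic decompositions}\label{basic}

Let $\widehat f(\tau,t)$ be the Fourier transform in $y'$, and put
\[
\cR[a]f(x)=(2\pi)^{-2}\iint e^{i\inn\tau{S(x,t)}}a(x,t,\tau)\widehat f(\tau,t)\,d\tau\,dt .
\]
Let $\chi_k=\chi\cdot(\eta(2^{-k}|\tau|)-\eta(2^{1-k}|\tau|))$. Then $\cR=\sum_{k\ge1}\cR[\chi_k]$ up to a smoothing operator. The $x$- and $y$-gradients of $\inn\tau{S-y'}$ have size $|\tau|$. Hence, as in \cite[\S5]{PS}, $\cR[\chi_k]$ acts from frequencies $\approx2^k$ to frequencies $\approx2^k$, up to rapidly decreasing errors. By Littlewood--Paley theory the case $p=4$ of \eqref{main} follows from
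\begin{equation}\label{vector}
\Big\|\Big(\sum_k|2^{k/4}\cR[\chi_k]f_k|^2\Big)^{1/2}\Big\|_4\lc\|\mathbf f\|_4 .
\end{equation}
Here $\mathbf f=(f_k)$ is a finite sequence and $\|\mathbf f\|_p=\|(\sum|f_k|^2)^{1/2}\|_p$.

To integers $k\ge1$ and $0\le\ell\le k/2$ we always attach the parameters
\[
\la=2^k,\qquad\sigma=2^{-\ell},\qquad\rho=(\la\sigma)^{-1},\qquad r=(\la\sigma^2)^{-1}.
\]
Note that $\rho\le\la^{-1/2}\le\sigma$ and $r\le1$. Set $b_{k,0}=1$, $b_{k,\ell}=0$ for $\ell>k/2$, and otherwise
\[
b_{k,\ell}=\prod_{i=0}^N\eta(r^i\Delta_i/\sigma).
\]
Let $a_{k,\ell}=\chi_k(b_{k,\ell}-b_{k,\ell+1})$, so that $\chi_k=\sum_\ell a_{k,\ell}$. Since $b_{k,\ell}=1$ on the support of $b_{k,\ell+1}$, we have on the support of $a_{k,\ell}$
\begin{equation}\label{support}
B_r\lc\sigma,\qquad\text{and}\qquad B_r\ge4^{-N-1}\sigma\ \text{ if } r<1/2 .
\end{equation}

For $\nu\in\sigma\Z\cap[0,1)$ let $t_\nu=\eps_0\nu$, $X_\nu=X_{t_\nu}$ and $Y_\nu=Y_{t_\nu}$. Take a partition of unity $\{\vartheta_\nu\}$ on $[0,\eps_0]$ adapted to the intervals $|t-t_\nu|\le2\eps_0\sigma$, and define
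\[
F_\nu=F_{k,\ell,\nu}=\la^{1/4}\cR[\vartheta_\nu a_{k,\ell}]f_k,\qquad F_{k,\ell}=\sum_\nu F_{k,\ell,\nu}.
\]
Let $\bF_\nu$ be the vector with components $F_\nu$, $ZF_\nu$, $Z'ZF_\nu$, where $Z$ and $Z'$ run through $\rho Y_\nu$ and $\la^{-1}\partial_{x_i}$, $i=1,2,3$. Put
\[
F_\nu^\#=|\bF_\nu|+r|X_\nu\bF_\nu| .
\]
We write $a\in\fS=\fS_{k,\ell,\nu}$ if $a$ is supported in the support of $\vartheta_\nu a_{k,\ell}$ and, uniformly in $k,\ell,\nu$,
\begin{equation}\label{symbol}
|\partial_{x,t}^\alpha\partial_\tau^\beta\inn\tau{\nabla_\tau}^Ma|\lc_{\alpha,\beta,M}\sigma^{-|\alpha|}(\la\sigma)^{-|\beta|}.
\end{equation}

\begin{lemma}\label{amplitudes}
Each component of $\bF_\nu$ and of $rX_\nu\bF_\nu$ has the form $\la^{1/4}\cR[a]f_k$ with $a\in\fS$.
\end{lemma}

\begin{proof}
Let $\fS^1=\{a\in\fS:rX_ta\in\fS\}$. We have $rX_t(r^i\Delta_i)=r^{i+1}\Delta_{i+1}=O(B_r)$ for $i\le N$, so $\vartheta_\nu a_{k,\ell}\in\fS^1$. The class $\fS^1$ is preserved by $\sigma\partial_{x_i}$. It is also preserved under multiplication by $\Delta/\sigma$, by $(t-t_\nu)/\sigma$, and by smooth functions of $(x,t,\tau/\la)$.

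A vector field $Z$ turns the amplitude $a$ into $i\inn\tau{ZS}a+Za$. By Taylor's formula, with smooth $R_1$ and $R_2$,
\begin{align*}
\inn\tau{Y_\nu S}&=m|\tau|\Delta+(t_\nu-t)\inn\tau{R_1},\\
\inn\tau{X_\nu S}&=(t_\nu-t)m|\tau|\Delta+(t_\nu-t)^2\inn\tau{R_2}.
\end{align*}
Since $\la^{-1}\le\rho\le\sigma$, the fields $\rho Y_\nu$ and $\la^{-1}\partial_{x_i}$ preserve $\fS^1$. Since $X_\nu-X_t$ is $t_\nu-t$ times a smooth field, $rX_\nu$ maps $\fS^1$ to $\fS$.
\end{proof}

Define
\[
d_\nu=\|F_\nu^\#\|_4+\la^{-1}\|f_k\|_4,\quad
D_{k,\ell}^4=\sigma^{-1}\sum_\nu d_\nu^4,\quad
q_{k,\ell}=\sum_\nu|\bF_\nu|^2*w_\rho .
\]
We group together the pieces with $r=2^{-j}$, $j\ge0$:
\[
H_j^2=\sum_{k-2\ell=j}|F_{k,\ell}|^2,\qquad Q_j=\sum_{k-2\ell=j}q_{k,\ell}.
\]
The following two results are proved in \S\ref{L2} and \S\ref{general}, respectively.

\begin{proposition}\label{square}
For $i\ge0$,
\[
\sum_{k,\ell}D_{k,\ell}^4\lc\|\mathbf f\|_4^4,\qquad
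\sum_j\int Q_jQ_{j+i}\lc2^{-ci}\|\mathbf f\|_4^4 .
\]
\end{proposition}

\begin{thm}\label{decthm}
For $\Lambda\ge1$ and $j\ge0$,
\[
\big\|(H_j^2-C\Lambda Q_j)_+\big\|_2^2\lc\Lambda^{-c}\sum_{k-2\ell=j}D_{k,\ell}^4 .
\]
\end{thm}

\begin{proof}[Proof that these results imply \eqref{main}]
Let $\|\mathbf f\|_4=1$. The case $\Lambda=1$, $i=0$ gives $\sum_j\|H_j\|_4^4\lc1$. Split $H_j^2$ into $\min(H_j^2,C\Lambda Q_j)$ and the excess. By the Cauchy--Schwarz inequality,
\[
\sum_j\int H_j^2H_{j+i}^2\lc\Lambda^22^{-ci}+\Lambda^{-c/2}.
\]
With $\Lambda=2^{ci/4}$ this is $O(2^{-c'i})$ for some $c'>0$. Therefore
\begin{align*}
\int\Big(\sum_jH_j\Big)^4&\le24\sum_{i\ge0}\ \sum_{0\le i_1,i_2\le i}\ \sum_j\int(H_jH_{j+i})(H_{j+i_1}H_{j+i_2})\\
&\lc\sum_{i\ge0}(1+i)^22^{-c'i/2}\lc1.
\end{align*}
The square function in \eqref{vector} is at most $\sum_jH_j$, so the case $p=4$ is proved. The operator $\cR$ is bounded on $L^\infty$, and Bessel potentials of imaginary order map $L^\infty$ to $BMO$. Analytic interpolation \cite{FS} now gives $4<p<\infty$.
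\end{proof}

The failure of \eqref{main} for $p<4$ is shown in \S\ref{last}.

\section{$L^2$ estimates and square functions}\label{L2}

Let $a\in\fS$. In $\tau$ it is a bump function adapted to a rectangle of size $\la\sigma\times\la$ with long axis $(\phi,1)$. So the kernel of $\cR[a]$ is supported where $|t-t_\nu|\le2\eps_0\sigma$ and is bounded by a constant times
\[
\cK(x,y)=\la\rho^{-1}\big(1+|z|/\rho+\la|z_2+\phi(x,t)z_1|\big)^{-30},\qquad z=S(x,t)-y'.
\]
We have
\begin{equation}\label{kernel}
\int\cK\,(1+|z|/\rho)^{10}\,dy'\lc1,\qquad\int\cK\,(1+|z|/\rho)^{10}\,dx'\lc1 .
\end{equation}
For the second bound, use $z$ as the variable of integration and replace $\phi$ by its value at $z=0$. This is allowed because the error is $O(\la|z|^2)=O(|z|^2/\rho^2)$. It follows that $\|\cR[a]\|_{L^\infty\to L^\infty}\lc\sigma$. Also, by Lemma \ref{amplitudes} and the Cauchy--Schwarz inequality,
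\begin{equation}\label{pointwise}
r^{1/2}F_\nu^\#(x)^2\lc\int_{|t-t_\nu|\le2\eps_0\sigma}\cK(x,y)|f_k(y)|^2\,dy .
\end{equation}
Here and below $t$ is restricted to $[0,\eps_0]$.

\subsection{A Bessel inequality}

\begin{lemma}\label{bessel}
For fixed $k$ and $a_{\ell,\nu}\in\fS_{k,\ell,\nu}$,
\[
\sum_{\ell,\nu}\la\sigma\,\|\cR[a_{\ell,\nu}]f\|_2^2\lc\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $c_1=4^{-N-2}c_N$. We use a partition of unity with $2^{N+1}$ terms in the variables $\Delta_i/(c_1\sigma)$. This preserves $\fS$, and allows us to assume that $\varsigma_i\Delta_i\ge-c_1\sigma$ on the support of $a_{\ell,\nu}$, with signs independent of $\ell$ and $\nu$.

Let $a$ and $\tilde a$ be two of the amplitudes, with $\tilde\sigma\le\sigma$. We claim that
\begin{equation}\label{TT}
\|\cR[a]\cR[\tilde a]^*\|_{L^2\to L^2}\lc(\tilde\sigma/\sigma)^3(\la\sigma)^{-1}.
\end{equation}
This operator vanishes unless the $t$-supports meet. For given $a$ and $\tilde\sigma$ that leaves $O(\sigma/\tilde\sigma)$ choices of $\tilde a$, and for given $\tilde a$ and $\sigma$ it leaves $O(1)$ choices of $a$. So the lemma follows from \eqref{TT} by duality and Schur's test.

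Up to a constant the kernel in \eqref{TT} is
\[
\mathcal G(x,\tilde x)=\iint e^{i\inn\tau z}a(x,t,\tau)\overline{\tilde a(\tilde x,t,\tau)}\,d\tau\,dt,\qquad z=S(x,t)-S(\tilde x,t).
\]
Put $h=x_3-\tilde x_3$, $x^*=\exp(hX_t)\tilde x$ and $\Gamma=|z|+\sigma|h|$. Then $|x-x^*|\approx|z|$ and $|x-\tilde x|\lc\Gamma/\sigma$. In particular $\Gamma$ has the same order of magnitude for all $t$ in the support. We make two observations on the support of the integrand.

\emph{If $\la\tilde\sigma\Gamma\ge2$, then $\mathbf g=(\la z,\inn\tau{\dot z})$ satisfies $|\mathbf g|\gtrsim\la\Gamma$.} This is clear if $|z|\ge c\sigma|h|$. Otherwise $\Gamma\le2\sigma|h|$, so that $r\le|h|<1/2$. For small $c$, \eqref{support} gives $B_r(x^*)\ge4^{-N-1}\sigma/2$, and we have $\varsigma_i\Delta_i\ge-2c_1\sigma$ at $x^*$ and at $\tilde x$. By Lemma \ref{fiber}(ii), $|\inn\tau{\dot S(x^*,t)-\dot S(\tilde x,t)}|\gtrsim\la\sigma|h|$. Replacing $x^*$ by $x$ changes this by only $O(c\la\sigma|h|)$.

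\emph{If $\sigma/\tilde\sigma$ is large, then $\la\tilde\sigma\Gamma\gtrsim\sigma/\tilde\sigma$.} Suppose that $|h|\le\tilde r$ and $|z|\le c\sigma$. Since $r\le\tilde r$, Lemma \ref{fiber}(i) gives
\[
B_r(x)\lc B_{\tilde r}(\tilde x)+|z|\lc\tilde\sigma+c\sigma,
\]
contrary to \eqref{support}. Hence $\Gamma\gtrsim\sigma\tilde r$, which is the assertion.

When $\la\tilde\sigma\Gamma$ is large we integrate by parts with the operator
\[
-i|\mathbf g|^{-2}\big(\la^2\inn z{\nabla_\tau}+\inn\tau{\dot z}\partial_t\big).
\]
Any product of $\tilde\sigma\partial_t$, $\la\tilde\sigma\partial_\tau$ and $\inn\tau{\nabla_\tau}$ maps $\mathbf g$ to $O(|\mathbf g|)$, because $\la\tilde\sigma|x-\tilde x|\lc\la\Gamma$. So each step gains $(\la\tilde\sigma\Gamma)^{-1}$ and preserves the $(t,\tau)$-estimates in \eqref{symbol}, with $\tilde\sigma$ in place of $\sigma$. We then estimate the $\tau$-integral as before, and use the second observation. With $\widetilde\cK$ the majorant belonging to $\tilde\sigma$, this gives in all cases
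\[
|\mathcal G(x,\tilde x)|\lc\frac{(\tilde\sigma/\sigma)^3}{(1+\la\sigma\tilde\sigma|h|)^2}\int_{|t-t_{\tilde\nu}|\le2\eps_0\tilde\sigma}\widetilde\cK\big(\tilde x,(S(x,t),t)\big)\,dt .
\]
By \eqref{kernel}, the integral of the right side in $x$ or in $\tilde x$ is bounded by the right side of \eqref{TT}.
\end{proof}

\subsection{Proof of Proposition \ref{square}}
Interpolation of Lemma \ref{bessel} with the $L^\infty$ bound gives $\sum_{\ell,\nu}\la\sigma^{-1}\|\cR[a_{\ell,\nu}]f\|_4^4\lc\|f\|_4^4$. Hence $\sum_\ell D_{k,\ell}^4\lc\|f_k\|_4^4$, and the first assertion follows. Lemma \ref{bessel} also gives
\begin{equation}\label{bessel2}
\sum_{k,\ell,\nu}r^{-1/2}\|F_{k,\ell,\nu}^\#\|_2^2\lc\|\mathbf f\|_2^2 .
\end{equation}
By Plancherel's theorem and the Cauchy--Schwarz inequality, the second assertion follows from
\begin{equation}\label{spectrumQ}
\sum_j\|P_{2^{j+i}}Q_j\|_2^2\lc2^{-|i|/4}\|\mathbf f\|_4^4,\qquad i\in\Z .
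\end{equation}
In its proof $r=2^{-j}$ and $\mu=2^{j+i}$, and $(k,\ell)$ is subject to $k-2\ell=j$.

\emph{The case $i\le0$.} Let $R=1/\mu\ge r$. We claim that
\begin{equation}\label{lowinfty}
r^{1/2}Q_j*w_R\lc(r/R)\|\mathbf f\|_\infty^2 .
\end{equation}
It suffices to bound the average of $r^{1/2}\sum_{k,\nu}|\bF_\nu|^2$ over a ball with radius $R$ and center $x^0$, for $\|\mathbf f\|_\infty=1$. Split $\mathbf f$ into its restriction to the tube $\{|y'-S(x^0,t)|\le CR\}$ and the rest. The tube has measure $O(R^2)$, so by \eqref{bessel2} the first part contributes $O(rR^2/R^3)$. By \eqref{pointwise} and \eqref{kernel} the rest contributes $O(\sum_k\rho/R)=O(r/R)$. This proves \eqref{lowinfty}.

By \eqref{bessel2}, the sublinear map $\mathbf f\mapsto\{(r^{1/2}Q_j*w_R)^{1/2}\}_j$ is bounded from $L^2$ to $L^2$ if the $j$th copy of $\R^3$ carries the measure $r^{-1}dx$. Interpolation with \eqref{lowinfty} yields $\sum_j\|Q_j*w_R\|_2^2\lc2^i\|\mathbf f\|_4^4$. Finally, $|P_\mu Q_j|\lc Q_j*w_R$.

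\emph{The case $i>0$.} Let $s=2^{-i}$ and $\tilde w(x)=\mu^3(1+\mu|x|)^{-9}$. For dyadic intervals $J\subset[0,1)$ of length $s$ put
\[
u_{j,J}=\sum_{k:\,\ell\ge i}\ \sum_{\nu\in J}(F_\nu^\#)^2*\tilde w .
\]
Here $\rho\le1/\mu$, so \eqref{kernel} gives
\[
\int\tilde w(x-\tilde x)\cK(\tilde x,y)\,d\tilde x\lc\mu^2(1+\mu|S(x,t)-y'|)^{-3}.
\]
This bound does not depend on $k$. Hence $r^{1/2}u_{j,J}\lc s\|\mathbf f\|_\infty^2$ by \eqref{pointwise}. We interpolate as above, for the functions $(r^{1/2}u_{j,J}/s)^{1/2}$ and the measures $sr^{-1}dx$, and get
\begin{equation}\label{uJ}
\sum_{j,J}\|u_{j,J}\|_2^2\lc s\|\mathbf f\|_4^4 .
\end{equation}

The rest is a velocity averaging argument in the manner of \cite{GLPS}. Replace $U(x,t)$ by $U(\eta(|x|/2\eps_0)x,t)$. This does not change $X_t$ on the supports of the $F_\nu$, and now $\dot U$ and $\ddot U$ are independent everywhere. Let $\Psi_k$ have Fourier transform $\eta(|\xi|/2\mu)\widehat{w_\rho}(\xi)$. Since $P_\mu w_\rho=0$ for $\ell<i$,
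\[
P_\mu Q_j=P_\mu\sum_Jh_J,\qquad h_J=\sum_{k:\,\ell\ge i}\ \sum_{\nu\in J}|\bF_\nu|^2*\Psi_k .
\]
We have $|\Psi_k|+(\mu^{-1}+|x|)|\nabla\Psi_k|\lc\tilde w$. So the commutator of $X_\nu$ with convolution by $\Psi_k$ has kernel $O(\tilde w)$. Let $X_J$ be the field belonging to the left endpoint of $J$. Then $X_J-X_\nu=O(s)\nabla$ and $|X_\nu|\bF_\nu|^2|\lc r^{-1}(F_\nu^\#)^2$. As $1\le r^{-1}=s\mu$, we obtain
\[
|h_J|+\mu^{-1}|\nabla h_J|+(s\mu)^{-1}|X_Jh_J|\lc u_{j,J}.
\]

Let $\{\psi_T\}$ be a partition of unity adapted to cubes of side $s^{-1/2}/\mu\le s^{1/2}$. Let $v_J$ be the value of $X_J$ at the center of $T$. Then
\[
|\inn{v_J}\nabla(\psi_Th_J)|\lc\mu s^{1/2}\one_Tu_{j,J}.
\]
For $|\xi|\approx\mu$, \eqref{count} gives $\sum_J(1+|\inn\xi{v_J}|/(\mu s^{1/2}))^{-2}\lc s^{-3/4}$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\Big\|P_\mu\sum_J\psi_Th_J\Big\|_2^2\lc s^{-3/4}\sum_J\|\one_Tu_{j,J}\|_2^2 .
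\]
Now \eqref{cubes} gives $\|P_\mu Q_j\|_2^2\lc s^{-3/4}\sum_J\|u_{j,J}\|_2^2$, and \eqref{spectrumQ} follows from \eqref{uJ}. \qed

\section{Decoupling in a model case}\label{modelcase}

The notation in this section is self-contained. Let $v_\circ(b)=(b,b^2/2,1)$. We use the decoupling theorem for the cone $\zeta_1^2=2\zeta_2\zeta_3$ in the following form.

\begin{thmunnumbered}[\cite{BD}]
Let $A\ge1$, $\epsilon>0$ and $K\in\mathbb N$. For $b\in K^{-1}\Z\cap[0,1)$ let $g_b$ have spectrum in
\[
\{A^{-1}\le|\zeta_2|\le A,\quad|\inn\zeta{v_\circ'(b)}|\le AK^{-1},\quad|\inn\zeta{v_\circ(b)}|\le AK^{-2}\}.
\]
Then $\|\sum_bg_b\|_6^6\le C_{A,\epsilon}K^\epsilon\big(\sum_b\|g_b\|_6^2\big)^3$.
\end{thmunnumbered}

Let $v=(v_1,v_2,1)$ satisfy $\|v-v_\circ\|_{C^3[0,1]}\le K^{-2}$. Here $K$ is a large absolute power of $2$, chosen in Lemma \ref{weighted}. Let $n$ be a power of $2$. For $\nu\in n^{-1}\Z\cap[0,1)$ let $G_\nu$ be a Schwartz function with spectrum in $\{1/8\le|\zeta_2|\le8\}$. Put $X_\nu=\inn{v(\nu)}\nabla$, $Y_\nu=\inn{v'(\nu)}\nabla$ and
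\[
G_\nu^\#=|G_\nu|+n|X_\nu G_\nu|+n|Y_\nu G_\nu|+n^2|Y_\nu^2G_\nu| .
\]
The letters $I,J$ denote dyadic subintervals of $[0,1)$, and $b_J$ is the left endpoint of $J$. Let
\[
G_J=\sum_{\nu\in J}G_\nu,\qquad q_J=\sum_{\nu\in J}\big(|G_\nu|^2+n^2|Y_\nu G_\nu|^2\big)*w_n,
\]
and omit the subscript if $J=[0,1)$. For dyadic $s$ set $\kappa(s)=s+(ns)^{-1}$ and
\begin{gather*}
E_0^4=n\sum_\nu\|G_\nu^\#\|_4^4,\qquad E_s^4=s^{-1}\sum_{|J|=s}\|G_J\|_4^4,\\
E^4=E_0^4+\sum_{1/n\le s\le1}\kappa(s)^{1/100}E_s^4 .
\end{gather*}
The coefficients in the last sum add up to $O(1)$.

\begin{proposition}\label{modelprop}
(a) $|G_J|^2*w_n\lc q_J$ for every $J$.

(b) $\big\|\widehat{|G|^2}\big\|_{L^2(s/2\le|\zeta|\le s)}\lc\kappa(s)^{1/20}E^2$ for all $s\in2^{\Z}$.

(c) If $0<\delta\le1$ and $n\ge\delta^{-10}$, then $\|(|G|^2-C\delta^{-4}q)_+\|_2\lc\delta^{1/100}E^2$.
\end{proposition}

\subsection{A weighted inequality}
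Let $\theta_J$ be the set of $\zeta$ with $1/8\le|\zeta_2|\le8$ such that $|\inn\zeta{v(b)}|\le|J|^2$ and $|\inn\zeta{v'(b)}|\le|J|$ for some $b\in J$. For $x=\sum_{i=0}^2\alpha_iv^{(i)}(b_J)$ let $|x|_J=\max_i|J|^{2-i}|\alpha_i|$. If $J\subset I$, then $\theta_J\subset\theta_I$, and $|x|_J\le C|x|_I$ by Taylor's formula, with $C$ absolute. Let $\omega_J$ be the probability density proportional to $(1+K^{-2}|x|_J)^{-20}$.

\begin{lemma}\label{weighted}
Let $\delta$ be a power of $1/K$. For $|J|=\delta$ let $g_J$ have spectrum in $\theta_J$, and put $W=\sum_J|g_J|^2*\omega_J$. Then
\[
\int\Big|\sum_Jg_J\Big|^6\,W^{-1}\lc\delta^{-1-1/100}\sum_J\|g_J\|_4^4 .
\]
\end{lemma}

\begin{proof}
Let $g_I$ and $W_I$ be the partial sums over $J\subset I$, and discard those which vanish identically. For $I'\subset I$,
\begin{equation}\label{slow}
W_{I'}(x+y)\le(1+CK^{-2}|y|_I)^{20}\,W_{I'}(x).
\end{equation}
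Fix $I$ with $|I|=s\ge K\delta$, and let $I'$ run through its $K$ subintervals of length $s/K$. Put
\[
A_I\zeta=\big(s^{-1}\inn\zeta{v'(b_I)},\ \inn\zeta{v''(b_I)},\ s^{-2}\inn\zeta{v(b_I)}\big).
\]
Taylor's formula gives $s^{-2}\inn\zeta{v(b_I+sb)}=\inn{A_I\zeta}{v_\circ(b)}+O(K^{-2}|\zeta|)$ in $C^1[0,1]$. Hence the $K^{-2}$-neighborhoods of the sets $A_I\theta_{I'}$ lie in the plates of the decoupling theorem, with an absolute $A$.

Tile $\R^3$ by $|\cdot|_I$-cubes $T$ of side $K^2$ with centers $x_T$. Let $\varphi_T$ be Schwartz functions adapted to them, with $|\varphi_T|\ge1$ on $T$ and spectrum in $\{|A_I\zeta|\le K^{-2}\}$. By decoupling and H\"older's inequality with exponents $3,3,3$,
\[
\int_T|g_I|^6\le C_\epsilon K^\epsilon\Big(\sum_{I'}\|\varphi_Tg_{I'}\|_6^2\Big)^3
\le C_\epsilon K^{1+\epsilon}\,W_I(x_T)\sum_{I'}\frac{\|\varphi_Tg_{I'}\|_6^6}{W_{I'}(x_T)} .
\]
Divide by $W_I(x_T)$, sum in $T$ and use \eqref{slow}. With $C_\epsilon'$ independent of $K$,
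\[
\int|g_I|^6W_I^{-1}\le C_\epsilon'K^{1+\epsilon}\sum_{I'}\int|g_{I'}|^6W_{I'}^{-1}.
\]
Take $\epsilon=1/200$, fix $K$ with $C_\epsilon'\le K^{1/200}$, and iterate. At the last level $|g_J|^2\lc W_J$, by the local form of Bernstein's inequality.
\end{proof}

\subsection{High frequencies of square functions}
For $1/n\le\alpha\le1$ let $G_\nu^\alpha$ be obtained from $G_\nu$ by applying the multiplier $\eta(2\inn\zeta{v(\nu)}/\alpha)\,\eta(2\inn\zeta{v'(\nu)}/\alpha)$, and let $G_J^\alpha=\sum_{\nu\in J}G_\nu^\alpha$. The functions $(1-\eta(u))/u$ and $(1-\eta(u))/u^2$ are $L^4$ multipliers on the line. In particular,
\begin{equation}\label{tails}
\|G_\nu-G_\nu^\alpha\|_4\lc(n\alpha)^{-1}\|G_\nu^\#\|_4 .
\end{equation}

\begin{lemma}\label{high}
Let $1/n\le s\le\delta\le1$ be dyadic, and let $g=\sum_{|J|=\delta}|G_J|^2*m_J$ with probability measures $m_J$. Then
\[
\|\widehat g\|_{L^2(s/2\le|\zeta|\le s)}\lc\kappa(s)^{1/20}E^2,\qquad
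\|\widehat g\|_{L^2(|\zeta|\ge\delta)}\lc\kappa(\delta)^{1/20}E^2 .
\]
\end{lemma}

\begin{proof}
We have $|\widehat g|\le\sum|(G_I\overline{G_{I'}})^\wedge|$, summed over $|I|=|I'|=s$. Call a pair \emph{near} if $\operatorname{dist}(I,I')\le Cs$, with $C$ large.

For a pair which is not near, let $\nu\in I$, $\nu'\in I'$ and $d=|\nu-\nu'|$. Apply the multiplier $\eta(\inn\zeta{v'(\nu)}/(cd))$ to $G_\nu$. This changes $G_\nu$ by $O((nd)^{-2}\|G_\nu^\#\|_4)$ in $L^4$. On the new spectrum
\[
\zeta_1/\zeta_2=-v_2'(\nu)/v_1'(\nu)+O(cd).
\]
Treat $G_{\nu'}$ in the same way. Since $(v_2'/v_1')'\approx1$, the two new spectra are at distance $\gtrsim d$, so the modified product has no spectrum in $|\zeta|\le s$. In this region the pairs which are not near thus contribute at most a constant times
\[
\sum_{|\nu-\nu'|\ge s}(n|\nu-\nu'|)^{-2}\|G_\nu^\#\|_4\|G_{\nu'}^\#\|_4\lc(ns)^{-1}E_0^2 .
\]

We estimate the near pairs on the whole region $|\zeta|\ge s/2$. Let $\alpha=s(ns)^{-1/4}$. By \eqref{tails} and H\"older's inequality,
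\[
s^{-1}\sum_I\|G_I-G_I^\alpha\|_4^4\lc(ns)^2(n\alpha)^{-4}E_0^4=(ns)^{-1}E_0^4 .
\]
So replacing each $G_I$ by $G_I^\alpha$ costs $O((ns)^{-1/4}(E_s+E_0)^2)$ in $L^2$. On the spectrum of $G_I^\alpha\overline{G_{I'}^\alpha}$ we have $|\inn\zeta{v(b_I)}|\lc s^2+\alpha\lc s\,\kappa(s)^{1/4}$. By \eqref{count}, a point with $|\zeta|\ge s/2$ lies in $O(\kappa(s)^{1/8}/s)$ of these spectra. Altogether the near pairs contribute at most a constant times
\[
\kappa(s)^{1/16}(E_s+E_0)^2\lc\kappa(s)^{1/20}E^2 .
\]
This proves the first inequality. It also proves the second, since for $s=\delta$ only the pairs $I=I'$ occur in $g$.
\end{proof}

\subsection{Proof of Proposition \ref{modelprop}}
(a) Let $T$ be a cube of side $n$. Let $\varphi_T$ be a Schwartz function adapted to $T$, with $|\varphi_T|\ge1$ on $T$ and spectrum in $|\zeta|\le1/(16n)$. For $|\zeta_2|\ge1/16$ we have $\sum_\nu(1+n|\inn\zeta{v'(\nu)}|)^{-2}\lc1$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
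\[
\int_T|G_J|^2\lc\sum_{\nu\in J}\big(\|\varphi_TG_\nu\|_2^2+n^2\|Y_\nu(\varphi_TG_\nu)\|_2^2\big)\lc|T|\inf_Tq_J .
\]
Hence $|G_J|^2*w_n\lc q_J*w_n\lc q_J$.

(b) For $1/n\le s\le1$ this is Lemma \ref{high} with $\delta=1$ and the Dirac measure. For other $s$ use $\|G\|_4\le E$.

(c) Rounding $\delta$ up, we may assume that it is a power of $1/K$. For $|J|=\delta$ let $g_J=G_J^{\delta^2}$, which has spectrum in $\theta_J$. Let $g=\sum g_J$, and let $W$ be as in Lemma \ref{weighted}. By \eqref{tails},
\[
\sum_J\|G_J-g_J\|_4\lc\delta^{-2}n^{-1/2}E_0\le\delta^3E_0 .
\]
Also $\|G_J\|_4\lc E$. So $|G|^2-|g|^2$ and $\widetilde W-W$ are $O(\delta^3E^2)$ in $L^2$, where $\widetilde W=\sum_J|G_J|^2*\omega_J$. By Lemma \ref{weighted},
\[
\big\|(|g|^2-\delta^{-1/25}W)_+\big\|_2^2\le\delta^{1/25}\int|g|^6W^{-1}\lc\delta^{3/100}(E_\delta+E_0)^4\lc\delta^{1/50}E^4 .
\]

Split $\widetilde W$ into a low and a high part by the multiplier $\eta(n\delta|\zeta|)$. By Lemma \ref{high}, summed over $(n\delta)^{-1}\le s\le\delta$, the high part is $O(\delta^{1/20}E^2)$ in $L^2$. After multiplication by $\delta^{-1/25}$ this is $O(\delta^{1/100}E^2)$. The low part is pointwise $O(\delta^{-3}\widetilde W*w_n)$. Since $\delta^{-2}\le n$ we have $\omega_J*w_n\lc w_n$, and hence $\widetilde W*w_n\lc q$ by (a). This proves (c). \qed

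\section{Decoupling in the general case}\label{general}

We return to the notation of \S\ref{basic}. Fix $k$ and $\ell\ge10$. Write $F$, $D$, $q$ for $F_{k,\ell}$, $D_{k,\ell}$, $q_{k,\ell}$, and let $F_J=\sum_{\nu\in J}F_\nu$. On the support of $a_{k,\ell}$ we have $|\Delta|\le2\sigma$, and hence $|\tau_1|\le|\tau_2|/10$.

\subsection{Changes of variables}
Let $J_0\subset[0,1)$ be a dyadic interval of length $s_0=n\sigma$, $n\ge1$, and let $t_0=\eps_0b_{J_0}$. We use $(S(x,t_0),x_3)$ as coordinates, and keep the letters $x$, $S$ and $U$. Then \eqref{normal} still holds, and
\[
U(x,t_0)=0,\qquad\dot U(x,t_0)=m(x,t_0)\,(1,-\phi(x,t_0)).
\]
Let $\sum_T\psi_T^2=1$, with $\psi_T$ supported in and adapted to boundedly overlapping axis-parallel boxes $T$ with sides $\eps_0\rho$, $\eps_0\rho$ and $\eps_0\rho/s_0=\eps_0r/n$. We consider only boxes containing a point $x^0$ of the support of some $F_\nu$ with $\nu\in J_0$. Let $X_\nu^0$ and $Y_\nu^0$ be the fields with coefficients frozen at $x^0$.

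\begin{lemma}\label{freeze}
For all $\nu\in J_0$,
\[
\sum_{i=0}^2|(\rho Y_\nu^0)^i(\psi_TF_\nu)|\lc\one_T|\bF_\nu|,\qquad
\frac\rho{s_0}\,|X_\nu^0(\psi_TF_\nu)|\lc\one_TF_\nu^\# .
\]
\end{lemma}

\begin{proof}
Some $(x^0,t_1,\tau)$ with $|t_1-t_0|\lc s_0$ lies in the support of $a_{k,\ell}$. Note that $\Delta_1=-(X_t\phi)\tau_2/|\tau|$. By \eqref{support} and Lemma \ref{fiber}(i), $|X_{t_1}\phi(\cdot,t_1)|\lc\sigma/r$ on the curve $\exp(hX_{t_1})x^0$, $|h|\le\eps_0r/n$. Every point of $T$ is within $O(s_0)$ of this curve, and $X_{t_0}=\partial_{x_3}$. Hence $|\partial_{x_3}\phi(\cdot,t_0)|\lc\sigma/r+s_0$ on $T$. So the oscillation of $\phi(\cdot,t_0)$ on $T$ is at most a constant times
\[
\rho+(r/n)(\sigma/r+s_0)\lc\sigma .
\]

Let $\alpha(x)=m(x^0,t_0)/m(x,t_0)$. Since $T$ has diameter $O(1/n)$, we have on $T$ that $\alpha=1+O(1/n)$ and
\[
\dot U(x^0,t_0)=\alpha\dot U(x,t_0)+O(\sigma),\qquad\ddot U(x^0,t)=\alpha\ddot U(x,t)+O(1/n).
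\]
Integrate twice from $t_0$, using $s_0/n=\sigma$. For $0\le t-t_0\le\eps_0s_0$ we get
\[
\dot U(x^0,t)=\alpha\dot U(x,t)+O(\sigma),\qquad U(x^0,t)=\alpha U(x,t)+O(\sigma s_0).
\]
Also $U=(t-t_0)\dot U+O(s_0^2)$. Therefore, on $T$,
\[
Y_\nu^0=\alpha Y_\nu+\inn\beta{\nabla_{x'}},\qquad X_\nu^0=X_\nu+O(\sigma)Y_\nu+O(\sigma s_0)\nabla_{x'},
\]
where $\beta=O(\sigma)$ and $\nabla\alpha,\nabla\beta=O(1)$. Since $\rho\sigma=\la^{-1}$, $\rho^2\le\la^{-1}$ and $\rho/s_0\le r$, the derivatives falling on $F_\nu$ obey the asserted bounds. Finally, $\rho Y_\nu^0$ and $(\rho/s_0)X_\nu^0$ map bump functions adapted to $T$ to such functions.
\end{proof}

Let $\Pi$ be a smooth Fourier multiplier at scale $\la$ whose symbol is supported in $\{|\xi_1|+|\xi_3|\le|\xi_2|,\ \la/4\le|\xi_2|\le4\la\}$ and equals $1$ on $\{|\xi_1|+|\xi_3|\le|\xi_2|/2,\ \la/3\le|\xi_2|\le3\la\}$. The $x$-gradient of the phase is $(\tau,0)+O(\eps_0\la)$, and each $x$-derivative of the amplitude costs $\sigma^{-1}\le\la^{1/2}$. Integration by parts therefore gives
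\begin{equation}\label{Pi}
\|F_\nu-\Pi F_\nu\|_4\lc\la^{-10}\|f_k\|_4 .
\end{equation}
Put $G_\nu^T=\Pi(\psi_TF_\nu)$. Since $\sum_T|\psi_T(x)-\psi_T(y)|\lc|x-y|/\rho$, we have $\sum_T|[\Pi,\psi_T]F_\nu|\lc\sigma\,w_{1/\la}*|F_\nu|$. Together with \eqref{Pi} this gives $\sum_T\|\psi_TF_\nu-G_\nu^T\|_4^4\lc\sigma^4d_\nu^4$. By H\"older's inequality,
\begin{equation}\label{error}
\sum_T\|\psi_TF_J-G_J^T\|_4^4\lc|J|^3\sigma\sum_{\nu\in J}d_\nu^4,\qquad J\subset J_0,\quad |J|\ge\sigma .
\end{equation}

Fix $T$. Make the linear change of $x'$, of the form $I+O(\eps_0)$, which takes $\dot U(x^0,t_0)$ and $\ddot U(x^0,t_0)$ to $e_1$ and $e_2$. With $s_1=\eps_0s_0$, follow it by the dilation $x\mapsto\la(s_1x_1,x_2,s_1^2x_3)$. For $t=t_0+s_1b$ the frozen fields become $\la s_1^2\inn{v(b)}\nabla$ and $\la s_1\inn{v'(b)}\nabla$, where
\[
v(b)=\big(s_1^{-1}U_1(x^0,t),\ s_1^{-2}U_2(x^0,t),\ 1\big).
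\]
This curve is $O(\eps_0)$-close to $v_\circ$ in $C^3$. For small $\eps_0$ the $n$ functions $G_\nu^T$, $\nu\in J_0$, thus satisfy the hypotheses of \S\ref{modelcase}. The operators $nX_\nu$ and $nY_\nu$ of that section correspond to constant multiples of $(\rho/s_0)X_\nu^0$ and $\rho Y_\nu^0$, and these commute with $\Pi$. The Jacobian of the linear map cancels in Proposition \ref{modelprop}. So we may compute the quantities $E_0(T)$, $E_s(T)$, $E(T)$ before rescaling.

\subsection{Removal of the $\eps$-loss}

\begin{proposition}\label{lossless}
For dyadic $s\in[\sigma,1]$ we have $s^{-1}\sum_{|J|=s}\|F_J\|_4^4\lc D^4$. For $J_0=[0,1)$ we have $\sum_TE(T)^4\lc D^4$.
\end{proposition}

\begin{proof}
Let $A<\infty$ be the maximum over $s$ of the first expression. Fix $s_0$. By Lemma \ref{freeze} and \eqref{error},
\[
s_0^{-1}\sum_{|J_0|=s_0}\sum_TE_0(T)^4\lc D^4,\qquad s_0^{-1}\sum_{|J_0|=s_0}\sum_TE_s(T)^4\lc A+D^4 .
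\]
Hence the second bound also holds for $E(T)$.

In the model case $\|q\|_2\lc E_0^2$, and for every $0<\delta\le1$
\[
\|G\|_4^4\lc\delta^{-20}E_0^4+\delta^{1/50}E^4 .
\]
This follows from Proposition \ref{modelprop}(c) if $n\ge\delta^{-10}$, and from H\"older's inequality otherwise. Sum over $T$ and $J_0$, use \eqref{error} again, and take the maximum over $s_0$. We obtain $A\lc\delta^{-20}D^4+\delta^{1/50}A$. For a small fixed $\delta$ the last term can be absorbed.
\end{proof}

Now take $J_0=[0,1)$. The coordinates are then the original ones, the $T$ are cubes of side $\eps_0\rho$, and $n=1/\sigma$. The rescaling is a dilation by $\la$, up to a linear map of bounded distortion. By Lemma \ref{freeze}, the model square function of each $T$ is $O(q)$. Moreover
\[
|F|^2=\sum_T|\psi_TF|^2\le2\sum_T\one_T|G^T|^2+2\sum_T\one_T|\psi_TF-G^T|^2,
\]
and the last sum is $O(\sigma D^2)$ in $L^2$, by \eqref{error}. Proposition \ref{modelprop}(a) gives $\int_T|G^T|^2\lc|T|\inf_Tq$. Using this, part (c) and Proposition \ref{lossless}, we get
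\begin{align}
\|(|F|^2*w_\rho-Cq)_+\|_2&\lc\sigma D^2,\label{topa}\\
\|(|F|^2-C\delta^{-4}q)_+\|_2&\lc\delta^{1/100}D^2\qquad\text{if }\sigma\le\delta^{10}\le1.\label{topc}
\end{align}
By \eqref{error} we also have $\sum_T\||\psi_TF|^2-|G^T|^2\|_2^2\lc\sigma D^4$. So part (b) and \eqref{cubes} give
\begin{equation}\label{topb}
\|P_\mu|F|^2\|_2\lc\kappa_{k,\mu}^{1/20}D^2,\qquad\kappa_{k,\mu}:=\frac\mu\la+\frac1{\mu\rho},\qquad\rho^{-1}<\mu\le16\la .
\end{equation}
Finally, $|\Pi F|^2$ has spectrum in $|\xi|\le16\la$. By \eqref{Pi},
\begin{equation}\label{topd}
\Big\|\sum_{\mu>16\la}P_\mu|F|^2\Big\|_2\lc\sigma D^2 .
\end{equation}

\subsection{Proof of Theorem \ref{decthm}}
Fix $j$ and $0<\delta\le1/2$, and let $k-2\ell=j$. If $\sigma>\delta^{10}$, we use the Sobolev inequality on balls of radius $1/\la$:
\[
|F_{k,\ell}|^2\lc\sigma^{-1}\sum_\nu|\bF_\nu|^2*w_{1/\la}\lc\sigma^{-4}q_{k,\ell}\le\delta^{-40}q_{k,\ell}.
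\]

Let $\sigma\le\delta^{10}$, so that $\ell\ge10$. By \eqref{topc}, $|F_{k,\ell}|^2=g'+g''$ with $0\le g'\lc\delta^{-4}q_{k,\ell}$ and $\|g''\|_2\lc\delta^{1/100}D_{k,\ell}^2$. For $\rho^{-1}<\mu\le16\la$ put
\[
e_{k,\mu}=\begin{cases}P_\mu g''&\text{if }\kappa_{k,\mu}\ge\delta,\\ P_\mu|F_{k,\ell}|^2&\text{if }\kappa_{k,\mu}<\delta.\end{cases}
\]
In view of \eqref{topb} we have in both cases
\[
\|e_{k,\mu}\|_2\lc(\delta\,\kappa_{k,\mu})^{1/200}D_{k,\ell}^2 .
\]
The first case occurs for $O(\log(1/\delta))$ values of $\mu$, and for each of them $|P_\mu g'|\lc\delta^{-4}q_{k,\ell}*w_{1/\mu}\lc\delta^{-4}q_{k,\ell}$. The frequencies $\mu\le\rho^{-1}$ are covered by \eqref{topa}, and the frequencies $\mu>16\la$ by \eqref{topd}. Thus
\[
|F_{k,\ell}|^2\le C\delta^{-5}q_{k,\ell}+e_k+\sum_\mu e_{k,\mu},\qquad\|e_k\|_2\lc\sigma D_{k,\ell}^2 .
\]

It remains to sum in $k$. Clearly $\|\sum_ke_k\|_2^2\lc\delta^{20}\sum_kD_{k,\ell}^4$. For fixed $j$ both $\la=2^{j+2\ell}$ and $\rho^{-1}=2^{j+\ell}$ are geometric sequences. Hence the matrix $(\kappa_{k,\mu}^{1/200})$, restricted to $\rho^{-1}<\mu\le16\la$, has bounded row and column sums. By Plancherel's theorem and Schur's test,
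\[
\Big\|\sum_{k,\mu}e_{k,\mu}\Big\|_2^2\lc\sum_\mu\Big(\sum_k\|e_{k,\mu}\|_2\Big)^2\lc\delta^{1/100}\sum_kD_{k,\ell}^4 .
\]
The theorem follows with $\delta=\frac12\Lambda^{-1/40}$. \qed

\section{Further results and an open problem}\label{last}

\subsection{Necessity of $p\ge4$}
We complete the proof of Theorem \ref{mainthm} by a variable coefficient version of the usual random sign example (compare \cite{OS}, \cite{BGHS}). We may assume that $\operatorname{Re}\chi\gtrsim1$ for $x$ near $0$ and $t$ in some interval. For large $\la$ let $\sigma=\la^{-1/4}$ and $r=\la^{-1/2}$. Choose $\approx1/\sigma$ disjoint subintervals $I$ of length $\sigma$, with centers $t_I$.

Let $\xi_I'\perp\dot U(0,t_I)$ have second coordinate $1$, and define $\tau_I(t)$ by $S_{x'}(0,t)^\intercal\tau_I(t)=\xi_I'$. For $t\in I$,
\[
S_x(0,t)^\intercal\tau_I(t)=\big(\xi_I',-\inn{\xi_I'}{U(0,t)}\big)=\xi_I+O(\sigma^2),
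\]
with $\xi_I$ independent of $t$. Let $f_I(y)=e^{i\la\inn{\tau_I(t)}{y'-S(0,t)}}$ on $\{t\in I,\ |y'-S(0,t)|\le r\}$ and $f_I=0$ elsewhere. For $|x|\le2cr$ and $t\in I$ we have $f_I(S(x,t),t)=e^{i\la\inn{\xi_I}x}(1+O(c))$. Hence
\[
|\cR f_I(x+\pi\la^{-1}e_2)-\cR f_I(x)|\gtrsim\sigma,\qquad|x|\le cr .
\]
Recall that $\|g(\cdot+h)-g\|_p\lc|h|^{1/p}\|g\|_{L^p_{1/p}}$. If \eqref{main} holds, Khinchine's inequality for $\sum\pm f_I$ gives $\sigma^{1/2}r^{3/p}\lc\la^{-1/p}r^{2/p}$. This forces $p\ge4$.

\subsection{Two-sided folds}

\begin{corollary}
Suppose that the only singularities of both $\pi_L$ and $\pi_R$ are Whitney folds. Let $1<p<\infty$ and $\bar p=\max(p,p')$. Then $\cR$ maps $L^p_{\mathrm{comp}}$ to $L^p_{\alpha,\mathrm{loc}}$ for
\[
\alpha\le\min\Big\{\frac1{\bar p},\ \frac16+\frac1{3\bar p}\Big\}.
\]
\end{corollary}

\begin{proof}
Inequality \eqref{vector} shows that $\cR$ and $\cR^*$ map $L^4_\beta$ to $L^4_{\beta+1/4}$ locally, for every real $\beta$. By duality $\cR$ maps $L^{4/3}$ to $L^{4/3}_{1/4}$. A Fourier integral operator of order $-1/2$ with two-sided folds maps $L^2$ to $L^2_{1/3}$ locally \cite{MT}, and interpolation gives the range $4/3\le p\le4$. The range $p>4$ is Theorem \ref{mainthm}. For $p<4/3$ use analytic interpolation \cite{FS} with the $L^1$ bound for $\cR$, placing the Bessel potentials on the right, where those of imaginary order map $H^1$ to $L^1$. This gives $\cR:L^p_{-1/p'}\to L^p$, and the Littlewood--Paley localization of \S\ref{basic} shifts the two Sobolev indices by $1/p'$. Indeed, the same interpolation applies uniformly to each operator $\sum_k\pm\cR[\chi_k]$.
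\end{proof}

For the helix no larger $\alpha$ is possible \cite{OS}, \cite{BGHS}. The critical value of $\alpha$ is thus attained for every $p$.

\subsection{The remaining case}
Tameness excludes smooth families for which $\phi$ is flat at a point of some curve $\cM^y$ without being locally constant on it. An example is \eqref{model} with $\Phi=t\,e^{-1/x_3^2}\sin(1/x_3)$. There the fibers of $\pi_R$ have unboundedly many components, and the finite sorting by signs in Lemma \ref{bessel} is not available. We have neither proved nor disproved the $L^4\to L^4_{1/4}$ estimate for such families.

\end{document}
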